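\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label={\rm(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\GG}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\EE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\newcommand{\claim}[1]{\medskip\noindent{\bf (#1)}\ }

\title[Small separations and vertex stabilizers]{Small separations and vertex stabilizers: a growth gap for vertex transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a connected vertex transitive graph, finite or infinite, and let $A$ be a finite set containing at most half of its vertices. We prove that either the boundary of $A$ has at least $c|A|/\log^9|A|$ vertices, or $G$ has a system of imprimitivity with blocks of diameter $O(\log^9|A|)$, modulo which its vertex stabilizers have order $\exp(O(\log^5|A|))$. The dividing line is best possible up to the power of the logarithm. We also show that a vertex transitive graph of growth $\exp(o(r^{2/13}))$ has finite vertex stabilizers modulo finite blocks, and so is quasi-isometric to a Cayley graph. Trofimov proved this for polynomial growth, and Cornulier showed that it fails for some graphs of intermediate growth. As a consequence, the gap conjecture for vertex transitive graphs, with any exponent below $2/13$, is equivalent to Grigorchuk's gap conjecture for finitely generated groups with that exponent.
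\end{abstract}

\maketitle

\section{Overview}

The structure theorems for poorly expanding vertex transitive graphs have two parts. The first says that, once some small blocks are contracted, the vertex stabilizers are small, so the graph is essentially a Cayley graph. The second identifies the group. Both parts have so far been confined to the range of polynomial growth. Our main result, Theorem~\ref{main}, proves the first part whenever the graph has a separation whose expansion is below a fixed negative power of the logarithm of its size. Theorem~\ref{growth} gives the same conclusion under stretched exponential growth. Corollaries \ref{cor:gap}, \ref{cor:lc} and \ref{cor:perm} are applications to the gap conjecture, to locally compact groups and to finite permutation groups.

All graphs are connected and locally finite, and have at least two vertices. Logarithms are natural. We begin by reviewing the earlier results.

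\subsection*{Small Separations}

Let $G=(V,E)$ be vertex transitive. For $A\subseteq V$, the \emph{boundary} $\partial A$ consists of the vertices outside $A$ that have a neighbor in $A$. We write $B(x,r)$ for the ball of radius $r$ about $x$, and $b(r)$ for its size. A \emph{system of imprimitivity} is a partition $\sigma$ of $V$, into \emph{blocks}, that is preserved by $\Aut(G)$. The quotient graph is denoted by $G^\sigma$. We call $\sigma$ \emph{normal} if its blocks are the orbits of a normal subgroup of $\Aut(G)$. The \emph{residual order} of $\sigma$ is the order of the stabilizer of a block in the permutation group that $\Aut(G)$ induces on $\sigma$. Diameters of blocks are measured in $G$.

Our starting point is the following theorem, which we quote in a shortened form.

\begin{theorem}[DeVos and Mohar \cite{DM}]\label{dm}
Let $G$ be vertex transitive, and let $A$ be a finite non-empty set with $|A|\le\frac12|V|$ such that $A\cup\partial A$ induces a connected subgraph. Put $k=|\partial A|$, and suppose that $G$ has diameter at least $31(k+1)^2$. Then one of the following holds.
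\begin{enumerate}
\item $|A|\le 2k^3+k^2$.
\item There is a system of imprimitivity with blocks of size at most $k/2$, arranged along a cycle or a two-way infinite path that is preserved by $\Aut(G)$. Some interval of blocks contains $A$ and at most $\frac12k^3+k^2$ other vertices.
\end{enumerate}
\end{theorem}

The system in (ii) has residual order at most $2$. Thus a boundary of size less than about $|A|^{1/3}$ forces blocks with small residual order. For infinite Cayley graphs, Giannoudovardi \cite{Gia} obtained a ring-like structure from a boundary of size about $|A|^{1/2}$. The strongest general result that we know of is the next one. It rests on the structure theory of approximate groups \cite{BGT,Car}, and its constants are not effective.

\begin{theorem}[Tessera and Tointon {\cite[Corollary 2.4]{TT1}}]\label{tt}
For every $q$ there are $r_0$ and $s$ with the following property. If $G$ is vertex transitive and $b(r)\le r^q\,b(1)$ for some $r\ge r_0$, then $G$ has a normal system with blocks of diameter at most $\sqrt r$ and residual order at most $s$. The group induced on the blocks has a nilpotent subgroup of index at most $s$.
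\end{theorem}

By Lemma~\ref{csc} below, Theorem~\ref{tt} applies to large sets with $|\partial A|\le|A|^{1-\eps}$, for each fixed $\eps>0$. Our main theorem allows a boundary that is almost linear in $|A|$.

\begin{theorem}\label{main}
There is an absolute constant $C$ such that the following holds. Let $G$ be a vertex transitive graph, and let $A\subseteq V$ be finite with $2\le|A|\le\frac12|V|$. Then one of the following holds.
\begin{enumerate}
\item $|\partial A|\ge |A|/(C\log^9|A|)$.
\item $G$ has a normal system of residual order at most $\exp(C\log^5|A|)$, whose blocks have fewer than $|A|$ vertices and diameter at most $C\log^9|A|$. Moreover, some union $Q$ of blocks satisfies $|A\triangle Q|\le C|\partial A|\log^9|A|$.
\end{enumerate}
\end{theorem}

There is no assumption on the degree or on the diameter of $G$, and the constant is effective. The exponent $9$ in (i) cannot be replaced by a number less than $1$. Indeed, the Diestel--Leader graph $DL(2,2)$, a Cayley graph of the lamplighter group, has sets of size $(k+1)2^k$ with boundary of size $2^{k+2}$ for every $k$. Its vertex stabilizers have arbitrarily large orbits, and this rules out (ii).

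\subsection*{Growth of Graphs}

Let us call a vertex transitive graph \emph{almost discrete} if it has a system of imprimitivity with finite blocks and finite residual order. An almost discrete graph is quasi-isometric to a Cayley graph. Woess \cite{Woe} asked whether every vertex transitive graph is quasi-isometric to a Cayley graph, and Eskin, Fisher and Whyte \cite{EFW} gave a negative answer using graphs of exponential growth. At the other extreme, Gromov's theorem \cite{Gro} extends to graphs as follows.

\begin{theorem}[Trofimov \cite{Tro}]
Every vertex transitive graph of polynomial growth is almost discrete, and the blocks can be chosen so that the group induced on them is virtually nilpotent.
\end{theorem}

Trofimov conjectured that subexponential growth already suffices for the first conclusion. Cornulier \cite{Cor} disproved this with examples of intermediate growth. We show that the conjecture is true up to a stretched exponential bound, and that it is enough to know the size of a single ball.

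\begin{theorem}\label{growth}
There is an absolute constant $C_0$ such that the following holds. Let $G$ be a vertex transitive graph of degree $d$, let $r$ be a positive integer, and put $\ell=\log b(r)$.
\begin{enumerate}
\item If $r\ge C_0\ell^9$, then $G$ has a normal system with blocks of diameter at most $C_0\ell^9$ and residual order at most $\exp(C_0\ell^5)$.
\item If $r^2\ge C_0d\,\ell^{13}$, then $G$ has a normal system with finite blocks and finite residual order.
\end{enumerate}
In particular, if $G$ is not almost discrete, then
\[
b(r)\ge\exp\bigl((r^2/C_0d)^{1/13}\bigr)\qquad\text{for every }r\ge1.
\]
\end{theorem}

To our knowledge, no explicit superpolynomial lower bound was previously known for such graphs, or even for the vertex transitive graphs that are not quasi-isometric to Cayley graphs.

\subsection*{Growth of Groups}

Grigorchuk's gap conjecture with exponent $\beta$ states that a finitely generated group of growth below $\exp(r^\beta)$ is virtually nilpotent. It is open for every $\beta>0$; see \cite{Gri,EMST} for its present status. The best published bound for arbitrary groups is the following.

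\begin{theorem}[Shalom and Tao \cite{ST}]\label{st}
There is $c>0$ such that a finitely generated group is virtually nilpotent whenever, for some $r>1/c$, its ball of radius $r$ has at most $r^{c(\log\log r)^c}$ elements.
\end{theorem}

We do not prove the gap conjecture for finitely generated groups. Our theorems say nothing new about a graph whose stabilizers are already small, and, unlike Theorem~\ref{tt}, they give no nilpotency. They do settle the problem for all graphs that are not almost discrete, with exponent $2/13$. They also reduce the remaining case to finitely generated groups.

\begin{corollary}\label{cor:gap}
Let $G$ be a vertex transitive graph with $\liminf_{r\to\infty}r^{-2/13}\log b(r)=0$. Then $G$ is quasi-isometric to a Cayley graph whose balls of radius $r$ have size $O(b(r))$. Consequently:
\begin{enumerate}
\item For $0<\beta<2/13$, the statement ``growth at most $\exp(O(r^\beta))$ implies polynomial growth'' holds for all vertex transitive graphs if and only if it holds for all finitely generated groups.
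\item There is $c>0$ such that every vertex transitive graph with $b(r)\le r^{c(\log\log r)^c}$ for infinitely many $r$ has polynomial growth.
\end{enumerate}
\end{corollary}

Losert \cite{Los} proved that a compactly generated locally compact group of polynomial growth has a compact normal subgroup whose quotient is a Lie group. This also persists in our range. A subgroup $\Lambda$ is \emph{commensurated} if it meets each of its conjugates in a subgroup of finite index. Two subgroups are \emph{commensurable} if their intersection has finite index in both.

\begin{corollary}\label{cor:lc}
Let $\HH$ be a locally compact group with left Haar measure $\mu$, generated by a compact symmetric neighborhood $S$ of the identity. Suppose that $\liminf_{r\to\infty}r^{-2/13}\log\mu(S^r)=0$. Then:
\begin{enumerate}
\item Every open commensurated subgroup of $\HH$ is commensurable with an open normal subgroup.
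\item $\HH$ has a compact normal subgroup whose quotient is a Lie group.
\end{enumerate}
\end{corollary}

So every compactly generated, topologically simple, totally disconnected locally compact group that is not discrete has growth at least $\exp(cr^{2/13})$. By (i), the same bound holds for every finitely generated simple group with an infinite commensurated subgroup of infinite index. Part (i) may be compared with the theorem of Schlichting \cite{Sch} and of Bergman and Lenstra \cite{BL}, which reaches this conclusion when the indices $[\Lambda:\Lambda\cap g\Lambda g^{-1}]$ are bounded.

We expect the lamplighter graph to mark the true threshold.

\begin{conjecture}
If a vertex transitive graph is not almost discrete, then there is $c>0$ such that $|\partial A|\ge c|A|/\log|A|$ for every finite set $A$ with $|A|\ge2$.
\end{conjecture}

\subsection*{Finite Graphs}

A transitive permutation group is \emph{quasiprimitive} if all of its non-trivial normal subgroups are transitive.

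\begin{corollary}\label{cor:perm}
There is a constant $C$ with the following property. Let $\HH$ be a quasiprimitive group of automorphisms of a graph $G$ on $n$ vertices, and suppose that $|\HH|>\exp(C\log^5n)$. Then $G$ has diameter at most $C\log^9n$, and $|\partial A|\ge|A|/(C\log^9|A|)$ whenever $2\le|A|\le n/2$.
\end{corollary}

Large primitive groups are well understood through the classification of finite simple groups \cite{Cam}. The proof of Corollary~\ref{cor:perm} does not use the classification.

\subsection*{The Method}

We look for a subgroup $K$ of small index in a vertex stabilizer whose conjugates generate a group with finite orbits. To test a subgroup $K$, we add weighted edges, called \emph{shortcuts}, that join each vertex $x$ near the fixed vertex to the rest of its orbit $Kx$. We then add all images of these edges under $\Aut(G)$. If the shortcuts can be made very heavy without much reducing the return probability of the random walk, then they form finite components, and these are our blocks.

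The key tool is the Shortcut Lemma (Lemma~\ref{shortcut}). It says that the weight of the shortcuts can be doubled at almost no cost, provided that $K$ is first required to fix a few more vertices. Only $O(\ell)$ doublings are needed.

Two of the ingredients have well-known ancestors. Estimating the displacement of a convolution by a product of two small quantities is Gleason's method from Hilbert's fifth problem. Yamabe used it to control the group generated by small subgroups; see \cite{MZ,Tao}. The principle that slow growth makes harmonic maps essentially finite-dimensional comes from Kleiner \cite{Kle}, and its connection with entropy from Ozawa \cite{Oza} and Erschler and Ozawa \cite{EO}. As far as we know, the doubling scheme is new. It is what keeps all losses polynomial in $\ell$. We use neither Gromov's theorem nor the structure of approximate groups.

\section{Heat Kernels}\label{sec:heat}

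From now on, $G$ is vertex transitive, $\GG=\Aut(G)$, $o$ is a fixed vertex and $U$ is its stabilizer. With the topology of pointwise convergence, $\GG$ is locally compact and $U$ is a compact open subgroup. The group $\GG$ acts on the real Hilbert space $\ell^2(V)$ by permuting coordinates.

In this section we assume that $\GG$ is unimodular. The mass transport principle \cite[Chapter 8]{LP} then gives $\sum_zf(o,z)=\sum_zf(z,o)$ for every non-negative $\GG$-invariant function $f$ on $V\times V$. It follows that $\tau(X)=X(o,o)$ satisfies $\tau(XY)=\tau(YX)$ for all bounded operators $X,Y$ on $\ell^2(V)$ that commute with $\GG$.

A \emph{weighting} is a symmetric $\GG$-invariant function $w:V\times V\to[0,\infty)$ such that $w(o,\cdot)$ has finite support. Its support need not consist of edges of $G$. Its Laplacian and heat kernel are
\[
L_wf(x)=\sum_yw(x,y)\bigl(f(x)-f(y)\bigr),\qquad p^w_t(x,y)=e^{-tL_w}(x,y).
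\]
The kernel $p_t^w$ is symmetric and stochastic. By the spectral theorem, $t\mapsto p^w_t(o,o)$ is non-increasing and log-convex.

A \emph{field} is a map $F:V\to\ell^2(V)$ such that $F(gx)=gF(x)$ for all $g\in\GG$. Its \emph{energy} with respect to $w$ is
\[
\EE_w(F)=\tfrac12\sum_yw(o,y)\,\|F(y)-F(o)\|^2 .
\]
For distinct vertices $x,y$, let $w_{xy}$ be the weighting that is constant on the $\GG$-orbit of $\{x,y\}$, vanishes elsewhere, and has row sums $1$. Put $w_{xx}=0$. Then
\begin{equation}\label{eq:pair}
\EE_{w_{xy}}(F)=\tfrac12\|F(x)-F(y)\|^2 .
\end{equation}

Fix a time $T>0$, and define
\[
H(w)=-\log p^w_T(o,o),\qquad F_w(x)=\frac{p^w_{T/2}(x,\cdot)}{\sqrt{p^w_T(o,o)}} .
\]
Then $F_w$ is a field of unit vectors, and $\langle F_w(x),F_w(y)\rangle=p^w_T(x,y)/p^w_T(o,o)$. Hence, for every weighting $u$,
\begin{equation}\label{eq:trace}
\EE_u(F_w)=\frac{\tau(L_ue^{-TL_w})}{\tau(e^{-TL_w})} .
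\end{equation}
Part (ii) of the next lemma is the Peierls--Bogoliubov inequality.

\begin{lemma}\label{heat}
Let $w$ and $u$ be weightings. Then:
\begin{enumerate}
\item $\EE_w(F_w)\le H(w)/T$.
\item $H(w+u)\le H(w)+T\,\EE_u(F_w)$.
\item $\|F_{w+u}(o)-F_w(o)\|^2\le H(w+u)-H(w)$.
\item If $\|F_w(v)-F_w(o)\|\le1$, then $p_T^w(o,v)\ge\frac12e^{-H(w)}$. In particular, there are at most $2e^{H(w)}$ such vertices $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $t\mapsto-\log p^w_t(o,o)$ is concave and vanishes at $0$. By \eqref{eq:trace}, its derivative at $T$ is $\EE_w(F_w)$. This proves (i).

For (ii), put $X_s=-T(L_w+sL_u)$, $Y=-TL_u$ and $z(s)=\tau(e^{X_s})$. On self-adjoint operators commuting with $\GG$, the bilinear form
\[
(Y_1,Y_2)=\int_0^1\tau\bigl(Y_1e^{aX_s}Y_2e^{(1-a)X_s}\bigr)\,da
\]
is symmetric and positive semidefinite. By Duhamel's formula, $z=(I,I)$, $z'=(Y,I)$ and $z''=(Y,Y)$. The Cauchy--Schwarz inequality therefore shows that $\log z$ is convex. So $\log z(1)\ge\log z(0)+z'(0)/z(0)$, and this is (ii) by \eqref{eq:trace}.

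For (iii), let $g(s)=\tau(e^{-sL_w}e^{-(T-s)L_{w+u}})$. Left multiplication by $L_w$ and right multiplication by $L_{w+u}$ are commuting self-adjoint operators for the inner product $\tau(X^*Y)$. Hence $g$ is a positive mixture of exponential functions, and it is convex. Also $g'(0)=\tau(L_ue^{-TL_{w+u}})\ge0$ by \eqref{eq:trace}. Thus $g(T/2)\ge g(0)=e^{-H(w+u)}$, which says that
\[
\langle F_w(o),F_{w+u}(o)\rangle\ge e^{-(H(w+u)-H(w))/2}.
\]
Now use $2-2e^{-a/2}\le a$.

Finally, the hypothesis of (iv) means that $\langle F_w(v),F_w(o)\rangle\ge\frac12$.
\end{proof}

The weightings that we construct will have bounded $H(w)$, but we will have no bound on the entropy of their heat kernels. A truncated entropy serves instead.

\begin{lemma}\label{entropy}
Let $w$ be a weighting, and let $\theta,t_0>0$. There is $t\in(0,t_0]$ such that the field $\Phi(x)=\sqrt{p^w_t(x,\cdot)+\theta}-\sqrt\theta$ satisfies
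\[
\EE_w(\Phi)\le\frac{\log(1+1/\theta)}{4t_0}.
\]
\end{lemma}

\begin{proof}
Write $\Phi_t$ for this field. Its values lie in $\ell^2(V)$, because $\Phi_t(x)^2\le p^w_t(x,\cdot)$. Put $f=p^w_t(o,\cdot)$. The kernel $\Phi_t(x)(z)$ is symmetric, so mass transport gives
\[
\EE_w(\Phi_t)=\tfrac12\sum_{x,y}w(x,y)\Bigl(\sqrt{f(x)+\theta}-\sqrt{f(y)+\theta}\Bigr)^2 .
\]
Let $\phi(a)=(a+\theta)\log(1+a/\theta)-a$ and $S(t)=\sum_x\phi(f(x))$. For $0\le a\le1$ we have $0\le\phi(a)\le a\log(1+1/\theta)$. Hence $0\le S(t)\le\log(1+1/\theta)$. Since $\phi'(a)=\log(1+a/\theta)$, and since $(a-a')(\log a-\log a')\ge4(\sqrt a-\sqrt{a'})^2$ for $a,a'>0$, we get
\[
-S'(t)=\tfrac12\sum_{x,y}w(x,y)\bigl(f(x)-f(y)\bigr)\log\frac{f(x)+\theta}{f(y)+\theta}\ \ge\ 4\,\EE_w(\Phi_t).
\]
Integrating over $[0,t_0]$ proves the lemma.
\end{proof}

\section{Graphs with a Small Ball}

This section collects three standard facts, with proofs. Let $\mu$ be the left Haar measure on $\GG$ with $\mu(U)=1$. Let $\kappa$ be the modular homomorphism, so that $\mu(Xg)=\kappa(g)\mu(X)$. The set $S=\{g\in\GG:\dist(o,go)\le1\}$ is symmetric, and $S^r=\{g:\dist(o,go)\le r\}$ for $r\ge1$. For $A\subseteq V$, the set $\tilde A=\{g:go\in A\}$ has measure $|A|$.

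The first fact is the inequality of Coulhon and Saloff-Coste \cite{CSC}; see \cite[Section 5]{TT2} for the vertex transitive case.

\begin{lemma}\label{csc}
Let $A$ be a finite non-empty vertex-set, and let $r$ be a positive integer.
\begin{enumerate}
\item If $20r|\partial A|\le|A|$, then $b(r)\le\frac32|A|$.
\item If $\GG$ is unimodular and $y\in S^r$, then $\mu\{g\in\tilde A:gy\notin\tilde A\}\le r|\partial A|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps=|\partial A|/|A|$. For $s\in S$ we have $\mu(\tilde As\setminus\tilde A)\le\eps|A|$. Applying this to $s$ and $s^{-1}$ gives $(1+\eps)^{-1}\le\kappa(s)\le1+\eps$. If $y=s_1\cdots s_r$ with $s_i\in S$, then
\[
\tilde Ay\setminus\tilde A\ \subseteq\ \bigcup_{i=1}^r(\tilde As_i\setminus\tilde A)s_{i+1}\cdots s_r .
\]
When $\kappa=1$, this gives (ii). Under the hypothesis of (i), it gives
\[
\mu(\tilde A\cap\tilde Ay)\ge\bigl((1+\eps)^{-r}-r\eps(1+\eps)^r\bigr)|A|\ge\tfrac23|A|
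\]
for every $y\in S^r$. Therefore
\[
\tfrac23|A|\,b(r)\le\int_{S^r}\mu(\tilde A\cap\tilde Ay^{-1})\,dy=\int_{\tilde A}\mu(S^r\cap g^{-1}\tilde A)\,dg\le|A|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{orbits}
Suppose that $G$ has degree $d$ and that $b(r)<2^r$. Then $\GG$ is unimodular, and $G$ has a connected spanning subgraph $G_0$ whose edge-set is a union of $m$ orbits of $\GG$, where $m\le\min\{d,\log_2b(r)\}$.
\end{lemma}

\begin{proof}
We have $\kappa(g)=|Ugo|/|Ug^{-1}o|$ for every $g\in\GG$. So for $s\in S$, the rational number $\kappa(s)^r$ is a ratio of two positive integers that are less than $2^r$. This forces $\kappa(s)=1$, and so $\GG$ is unimodular.

Put $\HH_0=U$. As long as $\HH_{j-1}\ne\GG$, choose $s_j\in S\setminus\HH_{j-1}$ and put $\HH_j=\langle\HH_{j-1},s_j\rangle$. The $2^j$ vertices $s_j^{e_j}\cdots s_1^{e_1}o$ with $e_i\in\{0,1\}$ lie in $B(o,j)$. They are distinct, since a coincidence would give $s_i\in\HH_{i-1}$ for the largest index $i$ at which the exponents differ. Hence the process stops after $m<r$ steps, and $2^m\le b(r)$. The orbits of the edges $\{o,s_jo\}$ form the required subgraph. They are distinct, so $m\le d$.
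\end{proof}

Given such a subgraph $G_0$, we let $w_0$ be the sum of the weightings $w_{xy}$, with one edge $xy$ taken from each of its $m$ orbits. The row sums of $w_0$ are equal to $m$. Part (ii) of the next lemma is due to Davies \cite{Dav}.

\begin{lemma}\label{base}
Let $h\ge2$.
\begin{enumerate}
\item If $b(r)\le e^h$, then $H(w_0)\le\log b(r)+4mTh^2/r^2$.
\item If $mT\ge h$ and $p^{w_0}_T(o,v)\ge\frac12e^{-h}$, then $\dist(o,v)\le3\sqrt{mTh}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $L=L_{w_0}$ and $p=p_T^{w_0}$. For (i), define $g(x)=e^{-h\dist(o,x)/r}$ and $f(x)=g(x)-e^{-h}$ on $B(o,r)$, and let both functions vanish elsewhere. Then $\|g-f\|^2\le e^{-h}\le\frac14\|g\|^2$, so $\|f\|\ge\frac12\|g\|$. Charging each edge to its end closer to $o$, we get
\[
\langle f,Lf\rangle\le m(h/r)^2\|g\|^2\le4m(h/r)^2\|f\|^2.
\]
By Jensen's inequality and the bound $p(x,y)\le p(o,o)$,
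\[
e^{-4mTh^2/r^2}\|f\|^2\le\langle f,e^{-TL}f\rangle\le p(o,o)\|f\|_1^2\le p(o,o)\,b(r)\|f\|^2.
\]

For (ii), put $\gamma=\sqrt{h/(mT)}\le1$ and $\phi(x)=\min\{\dist(o,x),\dist(o,v)\}$. The operator $L'=e^{\gamma\phi}Le^{-\gamma\phi}$ satisfies
\[
\langle f,L'f\rangle\ge-m(\cosh\gamma-1)\|f\|^2\ge-m\gamma^2\|f\|^2
\]
for all $f\in\ell^2(V)$. Hence $e^{\gamma\dist(o,v)}p(o,v)\le\|e^{-TL'}\|\le e^{mT\gamma^2}=e^h$. It follows that $\dist(o,v)\le(2h+1)/\gamma\le3\sqrt{mTh}$.
\end{proof}

\section{The Shortcut Lemma}\label{sec:shortcut}

In this section $\GG$ is unimodular, and $G_0$ and $w_0$ are as above. Fix a positive integer $R$, and let $B$ be the ball of radius $R$ about $o$ in $G_0$. Note that $B$ is invariant under $U$. By \eqref{eq:pair} and the triangle inequality, every field satisfies
\begin{equation}\label{eq:path}
\|F(x)-F(o)\|^2\le2R^2\,\EE_{w_0}(F)\qquad(x\in B).
\end{equation}

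For a subgroup $K\le U$, let $P_K$ be the orthogonal projection of $\ell^2(V)$ onto the space of $K$-fixed vectors. If $F$ is a field, then $P_KF(x)$ is the average of $F$ over the finite orbit $Kx$. The \emph{shortcuts} of $K$ are given by the weighting
\[
w_K=\frac1{|B|}\sum_{x\in B}\frac1{|Kx|}\sum_{y\in Kx}w_{xy}.
\]
We write $\EE_K$ for $\EE_{w_K}$. The average of $\frac12\|F(x)-F(y)\|^2$ over $y\in Kx$ equals $\|(I-P_K)F(x)\|^2$. So \eqref{eq:pair} gives
\begin{equation}\label{eq:EK}
\EE_K(F)=\frac1{|B|}\sum_{x\in B}\|(I-P_K)F(x)\|^2 .
\end{equation}
In particular, $\EE_{K'}\le\EE_K$ whenever $K'\le K$.

We say that a weighting $w$ \emph{carries $K$ with weight $M$} if $w\ge w_0$ and $\EE_w(F)\ge M\EE_K(F)$ for every field $F$. The vector $F(o)$ is fixed by $U$. Hence \eqref{eq:path} and \eqref{eq:EK} show that $w_0$ carries $U$ with weight $1/(2R^2)$.

\begin{lemma}[Shortcut Lemma]\label{shortcut}
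Let $h\ge1$, $e^{-h}\le\delta\le1$ and $T\ge8R^2h^2/\delta$. Suppose that $w$ carries $K$ with weight $M>0$, and that $H(w)\le2h$. Then $K$ has a subgroup $K'$ of index at most $e^{3h/\delta}$ such that $w'=w+Mw_{K'}$ carries $K'$ with weight $2M$, and
\[
H(w')\le H(w)+800\,\delta h^2 .
\]
\end{lemma}

\begin{proof}
For every $K'\le K$ we have $\EE_{w'}\ge M\EE_K+M\EE_{K'}\ge2M\EE_{K'}$. So our task is to choose $K'$ for which $H(w')$ is small.

Write $p_t=p^w_t$ and $F=F_w$. Put $\theta=\delta e^{-2h}$, so that $\theta\ge e^{-3h}$. Lemma~\ref{entropy}, with $t_0=T/(4h)$, gives a time $t\le T/(4h)$ such that the field $\Phi(x)=\sqrt{p_t(x,\cdot)+\theta}-\sqrt\theta$ satisfies
\begin{equation}\label{eq:Phi}
\EE_w(\Phi)\le4h^2/T .
\end{equation}
Define a field of unit vectors by $F'(z)=p_{T/2-t}(z,\cdot)/\sqrt{p_{T-2t}(o,o)}$. By the semigroup property,
\begin{equation}\label{eq:conv}
F(x)=c\sum_zp_t(x,z)F'(z),\qquad\text{where }c^2=\frac{p_{T-2t}(o,o)}{p_T(o,o)} .
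\end{equation}
Log-convexity gives $c^2\le e^{2tH(w)/T}\le e$. Writing $\xi\otimes\xi$ for the operator $f\mapsto\langle f,\xi\rangle\xi$, we also have
\begin{equation}\label{eq:frame}
\sum_zF'(z)\otimes F'(z)=\frac{e^{-(T-2t)L_w}}{p_{T-2t}(o,o)}\le e^{2h}I .
\end{equation}

We now choose $K'$. The set $Z=\{z:p_t(o,z)\ge\theta\}$ is $U$-invariant and has at most $e^{3h}$ elements. The operator
\[
\Gamma=\sum_{z\in Z}p_t(o,z)\,F'(z)\otimes F'(z)
\]
is positive semidefinite, commutes with $U$, and has trace at most $1$. Let $W$ be the sum of its eigenspaces for the eigenvalues greater than $\delta$. Then $\dim W\le1/\delta$, and the orthogonal projection $\Pi$ onto $W$ commutes with $U$. The vectors $\Pi F'(z)$ with $z\in Z$ span $W$. Choose $Z_0\subseteq Z$ so that the vectors $\Pi F'(z)$ with $z\in Z_0$ form a basis of $W$, and let $K'$ be the pointwise stabilizer of $Z_0$ in $K$. Put $P=P_{K'}$. We proceed in three claims.

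\claim{1} We have $[K:K']\le e^{3h/\delta}$ and $\|(I-P)\Gamma(I-P)\|\le\delta$.

\smallskip
The index is at most $|Z|^{|Z_0|}\le e^{3h/\delta}$. If $g\in K'$ and $z\in Z_0$, then $g\Pi F'(z)=\Pi F'(gz)=\Pi F'(z)$. So $K'$ fixes $W$ pointwise, and the range of $I-P$ is orthogonal to $W$. This gives the second assertion.

\medskip
For $x\in V$, define an operator $\Psi_x$ on $\ell^2(V)$ by
\[
\Psi_xf=\sum_zf(z)\sqrt{p_t(x,z)+\theta}\;F'(z).
\]
It is bounded, by \eqref{eq:frame}.

\claim{2} For every $x\in B$ we have $\|(I-P)\Psi_x\|\le3\sqrt\delta$.

\smallskip
Since $p_t(o,z)<\theta$ outside $Z$, inequality \eqref{eq:frame} gives
\[
\Psi_o\Psi_o^*=\sum_z\bigl(p_t(o,z)+\theta\bigr)F'(z)\otimes F'(z)\le\Gamma+2\theta e^{2h}I=\Gamma+2\delta I .
\]
Hence $\|(I-P)\Psi_o\|\le\sqrt{3\delta}$ by claim (1). The vectors $F'(z)$ have norm $1$, so the Cauchy--Schwarz inequality gives $\|\Psi_x-\Psi_o\|\le\|\Phi(x)-\Phi(o)\|$. By \eqref{eq:path}, \eqref{eq:Phi} and $w\ge w_0$, the square of the latter is at most $8R^2h^2/T\le\delta$. The claim follows, since $\sqrt3+1<3$.

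\claim{3} We have $\EE_{K'}(F)\le200\,\delta\,\EE_{K'}(\Phi)$.

\smallskip
Let $x\in B$ and $y\in K'x$, and note that $y\in B$. Factoring $p_t(x,z)-p_t(y,z)$ as a difference of two squares, we obtain from \eqref{eq:conv} that
\[
F(x)-F(y)=c\,(\Psi_x+\Psi_y)\bigl(\Phi(x)-\Phi(y)\bigr).
\]
By claim (2),
\[
\bigl\|(I-P)\bigl(F(x)-F(y)\bigr)\bigr\|^2\le36e\,\delta\,\|\Phi(x)-\Phi(y)\|^2 .
\]
Average over $y\in K'x$. The average of the vectors $(I-P)(F(x)-F(y))$ is $(I-P)F(x)$, and the average of $\|\Phi(x)-\Phi(y)\|^2$ is $2\|(I-P)\Phi(x)\|^2$. By convexity,
\[
\|(I-P)F(x)\|^2\le72e\,\delta\,\|(I-P)\Phi(x)\|^2 .
\]
Since $72e<200$, the claim follows from \eqref{eq:EK}.

\medskip
To finish, recall that $M\EE_{K'}(\Phi)\le M\EE_K(\Phi)\le\EE_w(\Phi)$. By Lemma~\ref{heat}(ii), claim (3) and \eqref{eq:Phi},
\[
H(w')-H(w)\le TM\,\EE_{K'}(F)\le200\,\delta\,T\,\EE_w(\Phi)\le800\,\delta h^2 .\qedhere
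\]
\end{proof}

The essential point is that the cost of a doubling does not depend on $M$.

\section{Main Theorem}

We first iterate the Shortcut Lemma. We keep the notation $G_0$, $m$, $w_0$, and we continue to assume that $\GG$ is unimodular.

\begin{lemma}\label{blocks}
Let $h\ge30$ and $\frac1{16}\le\eps\le h$. Put
\[
\delta=\frac{\eps}{7200h^3},\qquad R=\Bigl\lceil\frac{41h^2}{\delta}\Bigr\rceil,\qquad T=\frac{8R^2h^2}{\delta}.
\]
Suppose that $b(R)\le e^h$ and $H(w_0)\le h$. Then $G$ has a normal system with finite blocks and residual order at most $\exp(28h^2/\delta)$. If $\eps=\frac1{16}$, then its blocks have diameter at most $3\sqrt{mTh}$.
\end{lemma}

\begin{proof}
Note that $e^{-h}\le\delta\le1$. Put $n=\lceil8h\rceil\le9h$. Starting from $w_0$, which carries $U$ with weight $1/(2R^2)$, apply the Shortcut Lemma $n$ times. The total increase of $H$ is at most $9h\cdot800\delta h^2=\eps\le h$, so the hypothesis $H\le2h$ holds at every step. We obtain a weighting $w\ge w_0$ and a subgroup $K\le U$ such that $w$ carries $K$ with weight $M=2^n/(2R^2)$, and
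\[
H(w)\le H(w_0)+\eps\le2h,\qquad[U:K]\le\exp(27h^2/\delta).
\]
Put $F=F_w$. Let $G'$ be the graph on $V$ whose edges are the images under $\GG$ of the pairs $\{x,y\}$ with $x\in B$ and $y\in Kx\setminus\{x\}$. The vertex-sets of its components form a system of imprimitivity $\sigma'$. Let $D$ be the block containing $o$.

\claim{1} We have $|D|\le2e^{2h}$, and $\|F(v)-F(o)\|\le\frac12$ for every $v\in D$.

\smallskip
By Lemma~\ref{heat}(i), $\EE_K(F)\le\EE_w(F)/M\le2h/(TM)$. If $x\in B$ and $y\in Kx$, then \eqref{eq:EK} gives
\[
\|F(x)-F(y)\|^2\le4\|(I-P_K)F(x)\|^2\le\frac{8h|B|}{TM}=\frac{2\delta|B|}{h\,2^n}\le e^{-9h/2}.
\]
Since $F$ is a field, this bound holds across every edge of $G'$. Thus every vertex $v$ within $G'$-distance $2e^{2h}$ of $o$ satisfies $\|F(v)-F(o)\|\le2e^{-h/4}\le\frac12$. By Lemma~\ref{heat}(iv), there are at most $2e^{2h}$ such vertices. So they cannot include a vertex at each of the distances $0,1,\dots,\lfloor2e^{2h}\rfloor$. Hence they make up all of $D$.

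\medskip
Let $N$ be the kernel of the action of $\GG$ on $\sigma'$.

\claim{2} The index of $N$ in the stabilizer of $D$ is at most $\exp(28h^2/\delta)$.

\smallskip
For $v\in V$ and $j\ge0$, let $\GG_j(v)$ be the group of automorphisms that preserve every block of $\sigma'$ meeting the ball of radius $j$ about $v$ in $G_0$. Then $\GG_0(o)$ is the stabilizer of $D$, and it contains $U$ with index $|D|$. By the definition of $G'$,
\[
\GG_0(o)\ge\GG_1(o)\ge\dots\ge\GG_R(o)\ge K .
\]
By claim (1), $[\GG_0(o):K]\le\exp(28h^2/\delta)<2^R$. Hence $\GG_j(o)=\GG_{j+1}(o)$ for some $j<R$. By transitivity, the same equality holds at every vertex. If $u$ and $v$ are adjacent in $G_0$, then $\GG_j(u)=\GG_{j+1}(u)\le\GG_j(v)$, and the reverse inclusion holds by symmetry. As $G_0$ is connected, the group $\GG_j(v)$ does not depend on $v$. It therefore equals $N$. So $N\ge K$, and the claim follows.

\claim{3} If $\eps=\frac1{16}$, then $\dist(o,v)\le3\sqrt{mTh}$ for every $v\in D$.

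\smallskip
Put $F_0=F_{w_0}$. Lemma~\ref{heat}(iii) gives $\|F(x)-F_0(x)\|\le\frac14$ for $x=o$, and hence for every $x$. By claim (1), $\|F_0(v)-F_0(o)\|\le1$. Now apply Lemma~\ref{heat}(iv) and Lemma~\ref{base}(ii).

\medskip
Let $\sigma$ be the partition of $V$ into the orbits of $N$. It is a normal system that refines $\sigma'$, and the kernel of the action of $\GG$ on $\sigma$ is $N$. The stabilizer of the block $No$ preserves $D$. So claims (1)--(3), together with transitivity, show that $\sigma$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growth}]
Since $\ell\ge\log2$, the number $h=2\ell+60$ is $O(\ell)$. If $C_0$ is large, then either hypothesis implies $b(r)<2^r$. By Lemma~\ref{orbits}, $\GG$ is unimodular and we may choose $G_0$ with $m\le\min\{d,h\}$.

For (i) we take $\eps=\frac1{16}$ in Lemma~\ref{blocks}, so that $R=O(h^5)$ and $T=O(h^{15})$. For (ii) we take $\eps=h$, so that $R=O(h^4)$ and $T=O(h^{12})$. Then $mTh$ is $O(\ell^{17})$ in the first case, and $O(d\,\ell^{13})$ in the second. In both cases, if $C_0$ is large enough, we have
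\[
R\le r\qquad\text{and}\qquad8mTh\le r^2 .
\]
The first inequality gives $b(R)\le e^h$. The second, with Lemma~\ref{base}(i), gives $H(w_0)\le\ell+h/2\le h$. So Lemma~\ref{blocks} applies, and this proves (ii). In case (i), it gives blocks of diameter $O(\ell^{17/2})$ and residual order $\exp(O(\ell^5))$. The last assertion of the theorem is the contrapositive of (ii).
\end{proof}

We can now prove the theorem on separations.

\begin{proof}[Proof of Theorem \ref{main}]
Let $C$ be large compared with $C_0$, and suppose that (i) fails. Put $r=\lfloor|A|/(20|\partial A|)\rfloor$, so that $r\ge\frac1{40}C\log^9|A|$. By Lemma~\ref{csc}(i), $b(r)\le\frac32|A|$. Hence $\ell=\log b(r)\le2\log|A|$, and $r\ge4C_0\ell^9$. Theorem~\ref{growth}(i) gives a normal system $\sigma$ of residual order at most $\exp(C_0\ell^5)$, whose blocks have diameter $\rho\le C_0\ell^9\le r/4$.

Since $b(r)<|V|$, some vertex is at distance $2\rho+1\le r-\rho$ from $o$. So $B(o,r)$ contains two disjoint balls of radius $\rho$, and every block has at most $b(\rho)\le\frac12b(r)<|A|$ vertices.

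It remains to find $Q$. If $\rho=0$, take $Q=A$. Otherwise, let $D$ be the block containing $o$, and for each $v\in D$ choose $y_v\in\GG$ with $y_vo=v$. For $g\in\GG$, the vertices $gy_vo$ run through the block containing $go$. The group $\GG$ is unimodular by Lemma~\ref{orbits}, and $y_v\in S^\rho$. Averaging Lemma~\ref{csc}(ii) over $v\in D$, we obtain
\[
\sum_{X\in\sigma}\frac{|X\cap A|\,|X\setminus A|}{|X|}\le\rho\,|\partial A| .
\]
Let $Q$ be the union of the blocks $X$ with $|X\cap A|>\frac12|X|$. Each block contributes $\min\{|X\cap A|,|X\setminus A|\}$ to $|A\triangle Q|$, and this is at most twice its term in the sum. Hence $|A\triangle Q|\le2\rho|\partial A|$, and (ii) holds.
\end{proof}

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
By Theorem~\ref{growth}(ii), $G$ has a normal system $\sigma$ with finite blocks and finite residual order $s$. The group $\HH$ induced on $\sigma$ is generated by the finite set $S'$ of elements that send the block of $o$ to itself or to an adjacent block. The orbit map is a quasi-isometry from the Cayley graph of $(\HH,S')$ to $G^\sigma$. The graph $G^\sigma$ is quasi-isometric to $G$, since the blocks have bounded diameter.

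Because $\sigma$ is normal, every path in $G^\sigma$ that starts at the block of $o$ lifts to a path in $G$ that starts at $o$. Hence $|(S')^r|\le s\,b(r)$. Polynomial growth is preserved by quasi-isometries. This gives the non-trivial direction of (i). Part (ii) follows from Theorem~\ref{st}, after decreasing $c$ to absorb the factor $s$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lc}]
Let $\Lambda\ne\HH$ be open and commensurated. Then $\Lambda S\Lambda=Y\Lambda$ for some finite set $Y$ containing the identity. Form a graph $G$ on $\HH/\Lambda$ by joining distinct cosets $x\Lambda$ and $y\Lambda$ when $x^{-1}y\in\Lambda S\Lambda$. This graph is connected and locally finite, and $\HH$ acts transitively on it.

Since $\Lambda Y\subseteq Y\Lambda$, every coset within distance $r$ of $\Lambda$ meets $Y^r$. Choose a compact neighborhood $O\subseteq\Lambda$ of the identity, and an integer $a$ with $Y\cup O\subseteq S^a$. Each of these cosets contains a left translate of $O$ that lies in $S^{a(r+1)}$. Hence $b(r)\mu(O)\le\mu(S^{a(r+1)})$, and Theorem~\ref{growth}(ii) shows that $G$ is almost discrete.

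Let $N$ be the kernel of the action of $\HH$ on the blocks. It is a closed normal subgroup. The index $[N:N\cap\Lambda]$ is finite because the blocks are finite, and $[\Lambda:N\cap\Lambda]$ is finite because the residual order is finite. In particular, $N$ is open. This proves (i).

For (ii), let $\HH^\circ$ be the identity component of $\HH$. By van Dantzig's theorem, $\HH/\HH^\circ$ has a compact open subgroup. Its preimage $\Lambda$ is open and commensurated. By (i), there is an open normal subgroup $N$ of $\HH$ such that $N/\HH^\circ$ is compact. By the theorems of Gleason, Yamabe and Iwasawa (see \cite{MZ}), such a group $N$ has a largest compact normal subgroup $K$, and $N/K$ is a Lie group. Then $K$ is normal in $\HH$. The quotient $\HH/K$ has an open Lie subgroup, so it is a Lie group.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perm}]
Let $C$ be large, and suppose that one of the two conclusions fails. Apply Theorem~\ref{growth}(i) with $r$ equal to the diameter of $G$, or apply Theorem~\ref{main} to the offending set. In either case we obtain a system $\sigma$ with at least two blocks and residual order $\exp(O(\log^5n))$. The kernel of the action of $\HH$ on $\sigma$ is an intransitive normal subgroup, so it is trivial. Hence $|\HH|\le n\exp(O(\log^5n))$, a contradiction.
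\end{proof}

\end{document}
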